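\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\mB}{\mathcal B}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
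\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\title{\Large\textbf{Three-dimensional gravity capillary standing waves\\ on an unbounded fluid}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{small}
\textbf{Abstract.}
We consider the 3D gravity-capillary water waves equations over the whole plane, in finite or infinite depth, and ask whether the ring-shaped standing waves $J_0(k|x|)\cos(\om t)$ of the linear theory survive in the nonlinear problem. We prove that they do, for every positive surface tension, every frequency outside a set of Hausdorff dimension zero, and \emph{every} small amplitude. The same holds for the rotating waves $J_m(kr)\cos(\om t-m\theta)$, and one may add arbitrary harmonics with the same symmetry. The solutions are periodic in time, decay like $|x|^{-1/2}$, and have an asymptotic expansion with logarithmic phases. The proof combines a normal form localized in phase space, a virial estimate, and a far field analysis, within a fixed point argument.
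\emph{MSC2020:} 76B15, 76B45, 35B10 (35B40, 35S50).
\end{small}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}

The subject of this paper is the existence of time-periodic solutions of the three-dimensional water waves equations with gravity and surface tension. The main result (Theorem \ref{thm:main}) provides standing waves on a fluid that is unbounded in both horizontal directions. They decay at spatial infinity, and they exist for all small amplitudes. We first describe the background.

\medbreak
\noindent\textbf{Standing waves in two dimensions.}
Standing gravity waves were constructed by Plotnikov and Toland \cite{PT} in finite depth and by Iooss, Plotnikov and Toland \cite{IPT} in infinite depth. The case with surface tension was solved by Alazard and Baldi \cite{AB}, whose paper is our starting point. Quasi-periodic standing waves were then obtained in \cite{BM,BBHM}. In these works the free surface is a periodic curve, the linearized operator has small divisors, and solutions are found for parameters in a Cantor set.

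\medbreak
\noindent\textbf{Three dimensions.}
Most existence results for recurrent 3D motions concern waves that are steady in a translating frame, either doubly periodic \cite{RS,CN,IoP,BBM} or solitary \cite{BGSW}. Recently Feola, Montalto and Terracina \cite{FMT} constructed quasi-periodic travelling waves on a two-dimensional torus. Their proof relies on the conservation of momentum and on the absence of surface tension. With surface tension we know of no existence theorem for three-dimensional standing waves; see \cite{Num} for computations. The method of \cite{AB} makes the leading coefficient of the linearized operator constant through the arc length of the free surface, and this step has no analogue on a curved surface of dimension two.

\medbreak
\noindent\textbf{Cylindrical waves.}
On an unbounded fluid, a circular wave that converges to a point and spreads out again interferes with itself. In the linear theory this produces the standing wave
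\begin{equation}\label{bessel}
\eta=\e J_0(k|x|)\cos(\om t),\qquad \om^2=(g+\kappa k^2)\,k\tanh(hk),\qquad x\in\R^2 .
\end{equation}
Here $g$ is the gravity, $\kappa$ the surface tension and $h$ the depth. Nonlinear axisymmetric standing waves have been studied in circular basins by formal expansions \cite{Mack}, numerically \cite{TY}, and experimentally \cite{FFF}. Linear and weakly nonlinear spiral waves are considered in \cite{Spiral}. Three obstacles stand between \eqref{bessel} and an exact solution.
\begin{itemize}
\item The wave decays only like $|x|^{-1/2}$. Both the quadratic and the cubic terms of the equation are then of long range, and cannot be treated as perturbations.
\item Every harmonic $l\om$, $l\neq0$, lies in the continuous spectrum, so it can be radiated with the same slow decay. Infinitely many waves interact up to infinity, and in presence of surface tension they have three-wave resonances.
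\item The equation is quasi-linear, and inverting its linear part does not recover the derivatives contained in the nonlinearity.
\end{itemize}

\medbreak
\noindent\textbf{Main result.}
Theorem \ref{thm:main} says that, for all $\kappa>0$ and $0<h\le\infty$, for all $\om$ outside a set of Hausdorff dimension zero, and for all small $\e$, the wave \eqref{bessel} is the leading term of an exact solution with the same frequency. It applies in fact to every smooth linear wave
\[
\sum_{l\ge1}c_lJ_{ml}(k_lr)\cos\big(l(\om t-m\theta)\big),\qquad m=0,1,2,\dots,
\]
where $k_l$ is the wave number of the frequency $l\om$. Thus each frequency carries a family of solutions with infinitely many free parameters. The theorem also describes the solutions as $r\to\infty$. Their energy is infinite; by contrast, small and sufficiently localized data disperse in deep water \cite{DIPP}.

\medskip

The closest results in spirit concern semilinear equations. Slowly decaying time-periodic solutions, called weakly localized breathers, were found by Scheider \cite{Sch} for the cubic Klein-Gordon equation on $\R^3$, and by Mandel and Scheider \cite{MS} for other semilinear wave equations. For nonlinear Helmholtz equations see \cite{Ev,GHSZ}. These works rest on estimates for the free resolvent, which are not enough here.

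Our main observation is the following. In the norm of the energy, the linearized quadratic terms have size $\e|x|^{-1/2}|\xi|^{-1/2}$ at the point $(x,\xi)$ of phase space. A virial estimate tolerates self-adjoint perturbations of size $\e|x|^{-1}$, so these terms are harmless where $|x|\lesssim|\xi|$. A normal form that removes them costs a factor $|\xi|$, so it is bounded where $|\xi|\lesssim|x|$. \emph{The two regions cover the phase space.} Hence a normal form restricted to the second region is all that is needed, and the operator is never reduced to constant coefficients.

Several tools come from elsewhere. Normal forms for dispersive equations go back to Shatah \cite{Sh}. That resonances between non-parallel waves are harmless for waves issued from one centre is the idea of space resonances \cite{GMS}. Virial and Morawetz identities for water waves are in \cite{BO,AZ,AIT}. We let a high norm grow and recover the sharp decay of a low norm from an ODE, as is done for modified scattering in \cite{AD,IP}, with the radius in the role of time. We use Meyer's linearization formula \cite{Me}. Replacing the Nash-Moser scheme by paralinearization and a fixed point theorem is an idea of H\"ormander \cite{Ho}, developed by Alazard and Shao \cite{AS}.

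\medskip

The paper is organized as follows. Section \ref{sec:main} contains the equation and the theorem, and Section \ref{sec:prelim} the operator calculus. The normal form is built in Section \ref{sec:nf}. The linearized operator is studied in Section \ref{sec:lin} and inverted from the right in Section \ref{sec:inv}. Section \ref{sec:far} proves the sharp decay. Section \ref{sec:fix} completes the construction and estimates the exceptional set of frequencies. Some standard estimates are left to the Appendix.

\section{The equation and main result}\label{sec:main}

An incompressible and irrotational fluid fills the region $\{-h<y<\eta(t,x)\}$, where $x\in\R^2$ and $0<h\le\infty$. Let $\psi$ be the value of the velocity potential on the free surface.

\begin{definition}
Let $\phi$ be the bounded harmonic function in the fluid region with $\phi=\psi$ on $y=\eta$ and, if $h<\infty$, with $\pa_y\phi=0$ on $y=-h$. The Dirichlet-Neumann operator is $G(\eta)\psi:=(\pa_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$, where $\nabla=\nabla_x$.
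\end{definition}

\noindent\textbf{Periodic solutions.}
We normalize $g=1$ and rescale time so that a solution of frequency $\om$ is defined for $t\in\T:=\R/2\pi\mathbb Z$. The Craig-Sulem-Zakharov equations for $u=(\eta,\psi)$ become $F(u)=0$, where
\begin{equation}\label{WW}
\begin{aligned}
F_1(u)&:=\om\pa_t\psi+\eta+\frac12|\nabla\psi|^2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}-\kappa\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},\\
F_2(u)&:=-\om\pa_t\eta+G(\eta)\psi .
\end{aligned}
\end{equation}
With this ordering of the equations, $F$ is the $L^2$ gradient of the Hamiltonian action.

\medbreak
\noindent\textbf{Symmetries.}
Fix an integer $m\ge0$ and let $(r,\theta)$ be polar coordinates. We call a pair of real functions \emph{symmetric} if it depends only on $(t-m\theta,r)$, its first component is even in $t-m\theta$, and its second component is odd in $t-m\theta$. This expresses invariance under $(t,\theta)\mapsto(t+m\alpha,\theta+\alpha)$ and under $(\eta,\psi)\mapsto(\eta,-\psi)(-t,x_1,-x_2)$. Hence $F$ preserves symmetric pairs. The second component of a symmetric pair has zero mean in time.

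\medbreak
\noindent\textbf{Linear waves.}
Let $G_0(\lm):=\lm\tanh(h\lm)$, with $G_0(\lm)=\lm$ if $h=\infty$. We also write $G_0$ for the operator $G_0(|D_x|)=G(0)$. Then
\[
L:=F'(0)=\begin{pmatrix}1-\kappa\Delta&\om\pa_t\\-\om\pa_t&G_0\end{pmatrix}.
\]
Let $K$ be the inverse of $\Omega(\lm):=\sqrt{(1+\kappa\lm^2)G_0(\lm)}$ on $(0,\infty)$, and $k_l:=K(|l|\om)$ for $l\neq0$. Note that $k_l\simeq|l|^{2/3}$. For every rapidly decreasing real sequence $(c_l)$, the pair
\begin{equation}\label{ubar}
\bar u:=\sum_{l\ge1}c_lJ_{ml}(k_lr)\Big(\cos l(t-m\theta),\ -\frac{1+\kappa k_l^2}{\om l}\sin l(t-m\theta)\Big)
\end{equation}
is a smooth symmetric solution of $L\bar u=0$. It is $O(r^{-1/2})$ together with all its derivatives.

\subsection{Main result}

We make one assumption on the frequency: there are $\gamma,\tau>0$ such that
\begin{equation}\label{NR}
|n_1k_{l_1}+\dots+n_pk_{l_p}|\ge\gamma\,l_p^{-\tau}
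\end{equation}
for all integers $1\le l_1<\dots<l_p$ and all nonzero integers $n_i$ with $1\le\sum|n_i|\le4$.

\begin{lemma}\label{lem:NR}
Let $\kappa>0$ and $0<h\le\infty$. The frequencies $\om>0$ that do not satisfy \eqref{NR} form a set of Hausdorff dimension zero.
\end{lemma}

This is proved in Section \ref{sec:measure}. We write $\jap x:=(1+|x|^2)^{1/2}$, and $\pa^\alpha$ for derivatives in $(t,x)$.

\begin{theorem}\label{thm:main}
Let $\kappa>0$, $0<h\le\infty$, and let $\om$ satisfy \eqref{NR}. Let $m\ge0$ and $n_*\ge3$ be integers, and let $\bar u$ be as in \eqref{ubar}. There are $\e_0,C>0$ such that, for every $\e\in(0,\e_0]$, the equation $F(u)=0$ has a symmetric solution $u=(\eta,\psi)\in C^{n_*}(\T\times\R^2)$ with
\begin{equation}\label{bounds}
|\pa^\alpha u|\le C\e\jap x^{-1/2},\qquad
|\pa^\alpha(u-\e\bar u)|\le C\e^2\jap x^{-1/2}\log(2+|x|),\qquad|\alpha|\le n_*.
\end{equation}
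Moreover there are $A_l\ge0$ and $\nu_l,\vartheta_l\in\R$ such that, uniformly for $r\ge1$,
\begin{equation}\label{asymp}
\eta=\frac1{\sqrt r}\sum_{l\ge1}A_l\cos(k_lr+\nu_l\log r+\vartheta_l)\cos l(t-m\theta)+O(\e\,r^{-7/10}).
\end{equation}
They satisfy
\begin{equation}\label{ampl}
\Big|A_l-\e|c_l|\sqrt{2/(\pi k_l)}\Big|\le C\e^2|\log\e|\,l^{-n_*},\qquad \nu_l=\sum_{l'\ge1}\beta_{ll'}A_{l'}^2,
\end{equation}
where the real coefficients $\beta_{ll'}$ depend only on $\kappa,h,\om$.
\end{theorem}

Let us comment on the statement.
\begin{enumerate}
\item For $m=0$ the solutions are standing waves: the whole fluid is at rest at $t=0$ and $t=\pi$. For $m\ge1$ they rotate about the vertical axis. If $\bar u\ne0$, then \eqref{ampl} shows that the rate $r^{-1/2}$ is exact.
\item Condition \eqref{NR} involves only the linear dispersion relation. It excludes resonances among three or four parallel plane waves. No amplitude is discarded during the construction.
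\item Surface tension is needed for the balance described in the Introduction. In the linear analysis, the rotational symmetry is used only in Lemma \ref{lem:Z}, to dispose of the resonances between non-parallel waves.
\end{enumerate}

\begin{remark}
The proof gives neither uniqueness nor continuous dependence on $\e$. It does not cover waves with arbitrary angular dependence, nor doubly periodic standing waves with surface tension.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notations.}
We denote by $\jap{\cdot,\cdot}$ the pairing of $L^2(\T\times\R^2)$, by $T^*$ the adjoint of $T$, and by $f_l(x)$ the $l$-th Fourier coefficient of $f$ in time. ``Self-adjoint'' is meant in the formal sense.

\medbreak
\noindent\textbf{Pointwise weights.}
For a weight $\varpi(x)>0$, let $X^n[\varpi]$ be the space with norm
\[
\sup_{x\in\R^2}\varpi(x)^{-1}\|f\|_{H^n(\T\times B(x,1))},\qquad\text{and let}\quad X^n_a:=X^n[\jap x^{-a}].
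\]
For $n\ge2$ one has $X^n[\varpi]\cdot X^n[\varpi']\subset X^n[\varpi\varpi']$. We call \emph{admissible} the weights
\[
(\jap x^{-1}+\lm)^a\jap{x-x_*}^b,\qquad \lm\in[0,1],\quad a\in[0,2],\quad b\in[0,\tfrac12],\quad x_*\in\R^2 .
\]

\noindent\textbf{Orders of operators.}
Let $H^{\sigma,a}:=\jap x^{-a}L^2(\T,H^\sigma(\R^2))$. Unknowns and equations are measured, respectively, in
\[
E^{\sigma,a}:=H^{\sigma+1,a}\times H^{\sigma+\frac12,a},\qquad
E_*^{\sigma,a}:=H^{\sigma-1,a}\times H^{\sigma-\frac12,a}.
\]
Thus $E^{0,0}$ is the energy space, and $E_*^{\sigma,a}$ is the dual of $E^{-\sigma,-a}$.

\begin{definition}
An operator $T$ has \emph{order} $(\mu,\nu)$ if it is bounded from the space with indices $(\sigma+\mu,a+\nu)$ to the space with indices $(\sigma,a)$. It is of \emph{class} $(\mu,\nu)$ if, in addition, $[x\cdot\nabla,T]$ has order $(\mu,\nu+1)$.
\end{definition}

We use the scale $H$ for scalar operators. We use $E\to E$ for changes of unknown, $E\to E_*$ for linearized equations, and $E_*\to E$ for their inverses. The index $\sigma$ ranges in a fixed bounded interval, large enough for the finitely many compositions below. The weight exponents range in compact subsets of $(-2,2)$; all those that we need, including the intermediate ones in compositions, lie in $[-\frac32,\frac32]$. Orders and classes add under composition and are preserved by taking adjoints.

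\medbreak
\noindent\textbf{Fourier multipliers and a phase space cut-off.}
We consider symbols $p(\xi)$, possibly with values in operators between Hilbert spaces, that are bounded on $|\xi|\le1$ and satisfy there $|\pa_\xi^\alpha p|\lesssim|\xi|^{1-|\alpha|}$ for $\alpha\neq0$. Smooth functions of $(\xi,|\xi|)$ have this property. The multiplier is \emph{regular of order $\mu$} if $|\pa_\xi^\alpha p|\lesssim|\xi|^{\mu-|\alpha|}$ for $|\xi|\ge1$. It is \emph{rough of order $\mu$} if $|\pa_\xi^\alpha p|\lesssim|\xi|^\mu$ for $|\xi|\ge1$. A rough multiplier may also depend on the time frequency $l$, with uniform bounds.

Let $c_0>0$ be the constant fixed in Section \ref{sec:gap}. Take a real $\chi_0\in C_c^\infty(\R)$ equal to $1$ near $0$. Take a real radial Schwartz function $\varphi$ with $\hat\varphi=1$ near $0$ and $\hat\varphi=0$ for $|\xi|\ge c_0$. Let $\chi$ be the Weyl quantization of
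\[
\varphi*_x\chi_0\big(\jap\xi/\jap x\big).
\]
This operator is real and self-adjoint, and it commutes with rotations and reflections. It enlarges the support of a Fourier transform by at most $c_0$.

\begin{lemma}\label{lem:basic}
(i) For $n$ large and $0\le a\le1$, multiplication by $f\in X^n_a$ is of class $(0,-a)$.

(ii) A regular multiplier of order $\mu$ is of class $(\mu,0)$. A rough one has order $(\mu,0)$.

(iii) For every $b\ge0$, $\chi$ is of class $(-b,b)$ and $I-\chi$ is of class $(b,-b)$. The iterated commutators of $\chi$ with $\nabla$ have both properties. If $p$ is rough of order $\mu$, then $p\chi$ and $\chi p$ are of class $(\mu-b,b)$.

(iv) Multipliers of integer order $\mu\ge0$ map $X^{n+\mu}[\varpi]$ to $X^n[\varpi]$, and $\chi$ is bounded on $X^n[\varpi]$, uniformly for admissible $\varpi$. The operator $I-\chi$ maps $X^{n+2}_0$ to $X^n_2$.

For $\chi$, and for symbols that are smooth at $\xi=0$, all real weight exponents are allowed.
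\end{lemma}

The proof is in the Appendix.

\medbreak
\noindent\textbf{Properties of the Dirichlet-Neumann operator.}
We use Lannes' formula \cite{La}:
\begin{equation}\label{shape}
G'(\eta)[\dot\eta]\psi=-G(\eta)(B\dot\eta)-\dv(V\dot\eta),\quad
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\quad V:=\nabla\psi-B\nabla\eta .
\end{equation}
In particular, the part of $G(\eta)$ that is linear in $\eta$ is $G_1(\eta)=-\dv\eta\nabla-G_0\eta G_0$.

\begin{lemma}\label{lem:DN}
Let $n$ be large.

(i) For $\eta$ small in $X_0^{n+2}$, $G(\eta)$ is given by a power series in $\eta$, convergent in the norm of operators $X^{n+2}[\varpi]\to X^n[\varpi]$ for admissible $\varpi$. Each term is a sum of compositions of regular multipliers and of multiplications by $\eta$ and $\nabla\eta$.

(ii) If $\eta\in X^n_a$ with $0\le a\le1$, then $G_1(\eta)$ is of class $(0,-a)$.

(iii) If $\eta$ is small in $X^n_{1/2}$, then $G(\eta)-G_0-G_1(\eta)$ is of class $(1,-1)$, and analytic in $\eta$.
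\end{lemma}

\begin{proof}
Let $h_0:=\min(h,1)$, and flatten the surface by $y=z+(1+z/h_0)_+\eta(x)$. The Dirichlet integral becomes $\int(I+P)\nabla_{x,z}\phi\cdot\nabla_{x,z}\phi$. The symmetric matrix $P$ vanishes for $z<-h_0$. On the strip $-h_0<z<0$ it is polynomial in $z$, analytic in $(\eta,\nabla\eta)$, and zero when $(\eta,\nabla\eta)=0$.

Let $\mD\psi$ be the gradient of the harmonic extension of $\psi$ to the flat domain. Let $\mathbb P$ be the orthogonal projection onto the gradients of functions vanishing at $z=0$. The variational equation for $\phi$ reads $\nabla_{x,z}\phi=\mD\psi-\mathbb PP\nabla_{x,z}\phi$. Restricting $\mD$ and $\mathbb P$ to the strip, we obtain
\begin{equation}\label{DN}
G(\eta)=G_0+\mD^*P(I+\mathbb PP)^{-1}\mD .
\end{equation}
This holds for compactly supported $\psi$. By the maximum principle it extends to the smooth $\psi$ tending to zero at infinity that occur in this paper.

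We view $\mD$ and $\mathbb P$ as multipliers with values in $L^2(-h_0,0)^3$. Put $\mathsf d:=(i\xi,\pa_z)$. The symbol of $\mD$ is $\mathsf d[\cosh((z+h)|\xi|)/\cosh(h|\xi|)]$, or $\mathsf d\,e^{z|\xi|}$ if $h=\infty$. It is regular of order $\frac12$. The symbol of $\mathbb P$ is $\mathsf d\mathcal A(\xi)^{-1}\mathsf d^*$, where $\mathcal A(\xi)$ is defined by the form
\[
\|\mathsf df\|^2_{L^2(-h_0,0)}+|\xi|\tanh((h-h_0)|\xi|)\,|f(-h_0)|^2,\qquad f(0)=0 .
\]
This form is coercive and smooth in $(\xi,|\xi|)$. For $|\xi|\ge1$ its $\xi$-derivatives of order $j$ are $O(|\xi|^{-j}\|\mathsf df\|^2)$. So $\mathbb P$ is regular of order $0$. Now (i) and (iii) follow from \eqref{DN}, Lemma \ref{lem:basic} and the Neumann series.

For (ii), let $S:=-\Delta-G_0^2$, which is regular of every order. Then
\[
2G_1(\eta)=S\eta+\eta S+(\Delta\eta)+[G_0,[G_0,\eta]].
\]
Up to a smoothing multiplier, $G_0$ has a smooth symbol of order one. By symbolic calculus each commutator gains one derivative, so the last term has order $(0,-a)$. Commuting it with $x\cdot\nabla$ gives terms of the same form, in which $\eta$ is replaced by $x\cdot\nabla\eta$, or one $G_0$ by another regular multiplier of order one.
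\end{proof}

It follows that $F(u)=Lu+Q(u,u)+F_{\ge3}(u)$ is analytic near $0$ from $X^{n+3}_a$ to $X_a^n$. The sum of its Taylor terms of degree at least $j$ takes values in $X^n_{ja}$, as long as $ja\le2$. The quadratic part is
\[
Q(u,u)=\big(\tfrac12|\nabla\psi|^2-\tfrac12(G_0\psi)^2,\ G_1(\eta)\psi\big).
\]
It is the gradient of $\frac12\int\eta\,(|\nabla\psi|^2-(G_0\psi)^2)$. We take $Q$ to be a symmetric bilinear map. Then $q(u_1,u_2,u_3):=\jap{Q(u_1,u_2),u_3}$ is invariant under permutations.

\section{Normal form}\label{sec:nf}

\subsection{The characteristic set}\label{sec:gap}

\begin{lemma}\label{lem:gap}
There is $c\in(0,1)$ such that $|k_l+k_{l'}-k_{l+l'}|\ge c\,k_l$ for all $1\le l\le l'$.
\end{lemma}

\begin{proof}
As $y\to\infty$, $K(y)\sim\kappa^{-1/3}y^{2/3}$ and $K'(y)\sim\frac23\kappa^{-1/3}y^{-1/3}$. Hence
\[
k_{l+l'}-k_{l'}\le(\tfrac23+o(1))\,\kappa^{-1/3}\om^{2/3}\,l\,(l')^{-1/3}\qquad\text{as }l'\to\infty,
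\]
uniformly in $l\le l'$. This is at most $\frac34k_l$ except for finitely many pairs, and \eqref{NR} applies to those.
\end{proof}

We fix $c_0:=ck_1/100$. For $l\ne0$ write
\begin{equation}\label{dl}
\Omega(\lm)^2-\om^2l^2=(\lm-k_l)\,d_l(\lm).
\end{equation}
The function $d_l$ is the mean of $(\Omega^2)'$ between $k_l$ and $\lm$. So $d_l\simeq(\lm+k_l)^2$, and its derivatives are $O(\lm+k_l)$.

Let $\Lm_0$ be a smooth real function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define two multipliers by
\[
\Lm:=\Lm_0\Big(\frac{|\xi|-k_l}{c_0}\Big),\qquad
\Gamma:=\frac{1-\Lm}{(|\xi|-k_l)\,d_l(|\xi|)}\begin{pmatrix}G_0(|\xi|)&-i\om l\\ i\om l&1+\kappa|\xi|^2\end{pmatrix}\qquad(l\neq0).
\]
For $l=0$ set $\Lm:=\diag(0,1)$ and $\Gamma:=\diag((1+\kappa|\xi|^2)^{-1},0)$. Both operators are real and self-adjoint, they preserve symmetric pairs, and
\[
L\Gamma=\Gamma L=I-\Lm .
\]
The multiplier $\Lm$ is rough of order $0$. Since $|l|\simeq k_l^{3/2}$, the entries of $\Gamma$ are rough of orders $-1,-\frac12,-\frac12,0$. Thus $\Gamma:E_*\to E$ has order $(1,0)$. By Lemma \ref{lem:basic},
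\begin{equation}\label{classes}
\Gamma\chi\ \text{ is of class }(1-b,b)\text{ for }b\ge0,\qquad \Lm\chi,\ \chi\Lm\ \text{ are of class }(0,0).
\end{equation}

\subsection{The change of unknown}

Let $\Pi:=I-\chi(I-\Lm)=\chi\Lm+(I-\chi)$, which is of class $(0,0)$. Define
\[
T(v):=\tfrac13\big[Q(v,v)+Q(v,\Pi v)+Q(\Pi v,\Pi v)\big],\qquad \mB(v):=-\Gamma\chi T(v),
\]
\begin{equation}\label{newF}
\Phi(v):=v+\mB(v),\qquad \mF(v):=\Phi'(v)^*F(\Phi(v)).
\end{equation}
Thus $\mF$ is the gradient of the action composed with $\Phi$. The cubic part of the new action is
\[
\tfrac13q(v,v,v)+\jap{Lv,\mB(v)}=\tfrac13q(v,v,v)-\jap{v-\Pi v,T(v)}=\tfrac13q(\Pi v,\Pi v,\Pi v).
\]
Hence the quadratic part of $\mF$ is $\Pi^*Q(\Pi v,\Pi v)$. This is an algebraic identity, so it does not require the action to be finite. We write
\begin{equation}\label{ZN}
\mF(v)=Lv+Z(v,v)+N(v),\qquad Z(v_1,v_2):=\Lm\chi\,Q(\chi\Lm v_1,\chi\Lm v_2).
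\end{equation}
Every quadratic term of $N$ contains a factor $I-\chi$, acting on an input or on the output. The term $Z$ carries the three-wave resonances. On symmetric pairs it is negligible:

\begin{lemma}\label{lem:Z}
For every $n$ and all symmetric $v_1,v_2$,
\[
\|\jap x^nZ(v_1,v_2)\|_{H^n(\T\times\R^2)}\le C_n\prod_{i=1,2}\|\jap x^{-n}v_i\|_{H^{-n}(\T\times\R^2)} .
\]
\end{lemma}

\begin{proof}
By density and duality it suffices to bound $q(\chi\Lm v_1,\chi\Lm v_2,\chi\Lm v_3)$ by the product of three such norms, for symmetric Schwartz pairs $v_i$. Expand in time. Since $(\Lm v_i)_0=0$, we get a sum over nonzero $l_i$ with $l_1+l_2+l_3=0$. We may assume $|l_1|\le|l_2|<|l_3|=|l_1|+|l_2|$. Put $k:=k_{l_3}$ and $f_i:=(\chi\Lm v_i)_{l_i}$. Then
\[
\hat f_i(\xi)=\alpha_i(|\xi|)\,e^{-iml_i\arg\xi},\qquad\operatorname{supp}\alpha_i\subset[k_{l_i}-3c_0,k_{l_i}+3c_0].
\]
The corresponding term $\mathcal I$ is an integral over the triangles $\xi_1+\xi_2+\xi_3=0$. The symbol of $q$ is a trilinear form $q_\lm$ depending only on the sides $\lm_i=|\xi_i|$, because $2\xi_1\cdot\xi_2=\lm_3^2-\lm_1^2-\lm_2^2$. It is $O(k^2)$ with all its derivatives.

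If $k_{l_1}+k_{l_2}<k$, Lemma \ref{lem:gap} shows that there is no such triangle. Otherwise let $\lm_0$ be the half perimeter. On the box $|\lm_i-k_{l_i}|\le4c_0$, Lemma \ref{lem:gap} gives
\[
\lm_0-\lm_2\simeq\lm_0-\lm_3\simeq\lm_1,\qquad \lm_0-\lm_1\simeq\lm_0\simeq k .
\]
The area $S$ and the angle $\beta_i$ opposite to the side $\lm_i$ are given by
\[
S^2=\lm_0\prod_{i=1}^3(\lm_0-\lm_i),\qquad\tan\frac{\beta_i}2=\frac S{\lm_0(\lm_0-\lm_i)} .
\]
So $S\simeq k\lm_1$, $\beta_1\simeq\lm_1/k$ and $\beta_2\simeq1$, and each derivative in $(\lm_1,\lm_2,\lm_3)$ gains a factor $1/\lm_1$. Since $|l_i|\simeq\lm_i^{3/2}$, all derivatives of positive order of
\[
\Psi:=m\big[l_1(\pi-\beta_2)-l_2(\pi-\beta_1)\big]
\]
are $O(k^{1/2})$. Integrating over the rotations and the two orientations of the triangle, we find, with an absolute constant $C$,
\[
\mathcal I=C\int q_\lm[\alpha_1,\alpha_2,\alpha_3]\,\frac{\cos\Psi}S\prod_{i=1}^3\lm_i\,d\lm_i
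=\int_{\R^6}\mathcal T[\hat f_1(\xi_1),\hat f_2(\xi_2),\hat f_3(\xi_3)]\,d\xi_1d\xi_2d\xi_3 .
\]
Here $\mathcal T$ is a constant multiple of $q_\lm S^{-1}\cos\Psi\prod e^{iml_i\arg\xi_i}$, times a cut-off to the box. It is smooth on $\R^6$, its support has volume $O(k^3)$, and its derivatives of order $j$ are $O(k^{2+j/2})$. Therefore, for every integer $b\ge0$,
\[
|\mathcal I|\lesssim k^{4+(3n+b)/2}\,\|\jap x^{-n}f_1\|_{L^2}\|\jap x^{-n}f_2\|_{L^2}\|\jap x^{-n-b}f_3\|_{L^2}.
\]
Since $\chi$ has order $(-b,b)$ and $\Lm$ localizes at $|\xi|\simeq k$,
\[
\|\jap x^{-n-b}f_3\|_{L^2}\lesssim k^{n-b}|l_3|^n\,\|\jap x^{-n}v_3\|_{H^{-n}(\T\times\R^2)} .
\]
The same bound with $b=0$ holds for $f_1,f_2$. So $\mathcal I$ is bounded by the product of the three norms times $k^{4+9n-b/2}$. For $b$ large this is summable over $l_1,l_2$.
\end{proof}

\begin{lemma}\label{lem:cubic}
There is a fixed integer $\sigma$ with the following property. Let $n$ be large, $\frac13\le a\le\frac12$, and let $v$ be symmetric and small in $X_a^{n+\sigma}$. Then
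\[
\mF(v)-Lv=\mC(v,v,v)+\mR(v),\qquad \|\mB(v)\|_{X^n_{2a}}+\|\mR(v)\|_{X^n_{4a}}\lesssim\|v\|^2_{X^{n+\sigma}_a},
\]
and $\mB,\mR$ are continuous. The trilinear map $\mC$ is bounded from $\prod X^{n+\sigma}[\varpi_i]$ to $X^n[\varpi_1\varpi_2\varpi_3]$ whenever the $\varpi_i$ and their products are admissible. It commutes with translations in $(t,x)$, and with the antilinear map
\[
\mathcal J(\eta,\psi)(t,x):=(\bar\eta,-\bar\psi)(-t,-x).
\]
\end{lemma}

\begin{proof}
Let $\mC$ be the cubic Taylor term of $\mF$ with $\chi$ replaced by $I$ everywhere. It is built from $L,\Lm,\Gamma$ and the Taylor terms of $F$. All of these commute with translations and with $\mathcal J$, and Lemmas \ref{lem:basic} and \ref{lem:DN} give the bounds for $\mC$ and $\mB$. The remainder $\mR$ has three parts. The first is $Z(v,v)$. The second consists of terms of degree two or three containing $I-\chi$, which lie in $X^n_2$. The third consists of the terms of degree at least four, which lie in $X^n_{4a}$.
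\end{proof}

\section{Linearized equation}\label{sec:lin}

By \eqref{shape}, with $G=G(\eta)$,
\begin{equation}\label{linF}
F'(u)=\begin{pmatrix}1-\kappa\dv\mathsf c\nabla+B(\dv V)+BGB\ &\ \om\pa_t+V\cdot\nabla-BG\\ -\om\pa_t-\dv(V\,\cdot\,)-GB&G\end{pmatrix},
\end{equation}
where $\mathsf c$ is the Hessian of $p\mapsto\sqrt{1+|p|^2}$ at $p=\nabla\eta$. We write $\ad^\alpha T$ for the iterated commutators of $T$ with $\pa_t,\pa_{x_1},\pa_{x_2}$. No symmetry is assumed in the next lemma.

\begin{lemma}\label{lem:lin}
There is an integer $n_0$ such that, if $|v|:=\|v\|_{X^{n_0}_{1/2}}$ is small, the following holds.

(i) $\mB'(v)$ is of class $(0,0)$, and $N'(v)$ is self-adjoint and of class $(0,-1)$. Their norms are $O(|v|)$.

(ii) In the norm of operators of order $(0,-1)$,
\[
\|\ad^\alpha N'(v)\|\le C_\alpha\sum|\pa^{\beta_1}v|\cdots|\pa^{\beta_p}v|,
\]
where the sum is over $1\le p\le|\alpha|+1$ and $|\beta_1|+\dots+|\beta_p|\le|\alpha|$.

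(iii) If $|\alpha|\le1$ and $v,v'$ are small in $X^{n_0+1}_{1/2}$, then $\|\ad^\alpha(N'(v)-N'(v'))\|\lesssim\|v-v'\|_{X_{1/2}^{n_0+|\alpha|}}$.
\end{lemma}

\begin{proof}
Write $Q_u:=2Q(u,\cdot)$. The upper left entry of $Q_u$ is zero and the lower right entry is $G_1(\eta)$. The off-diagonal entries are $\nabla\psi\cdot\nabla-(G_0\psi)G_0$ and its adjoint. They lose one derivative, whereas order $(0,0)$ from $E$ to $E_*$ allows them to lose $\frac32$. By Lemma \ref{lem:DN}(ii), for $n$ large,
\begin{equation}\label{Qclass}
Q_u\ \text{ is of class }(-\tfrac12,-a)\qquad\text{if }u\in X^n_a,\ \ 0\le a\le1 .
\end{equation}
Now let $u$ be small in $X^n_{1/2}$. The functions $\mathsf c-I$, $B-G_0\psi$ and $V-\nabla\psi$ have weight $\jap x^{-1}$. So \eqref{linF} and Lemma \ref{lem:DN} show that $F_{\ge3}'(u)$ is of class $(0,-1)$.

By \eqref{Qclass}, $T'(v)$ is of class $(-\frac12,-\frac12)$. Using \eqref{classes} with $b=\frac12$ and with $b=0$, we obtain
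\begin{equation}\label{Bclass}
\begin{gathered}
\mB'(v)\ \text{ is of class }(0,0)\text{ and of class }(\tfrac12,-\tfrac12),\\
L\mB'(v)=-(I-\Lm)\chi T'(v)\ \text{ is of class }(-\tfrac12,-\tfrac12).
\end{gathered}
\end{equation}

Differentiating \eqref{newF} gives the self-adjoint operator
\[
\mF'(v)=\Phi'^*F'(\Phi(v))\Phi'+\mathcal H[F(\Phi(v))],\qquad
\jap{\mathcal H[f]z,z'}:=-\jap{\chi\Gamma f,T''[z,z']} .
\]
By the symmetry of $q$, $\mathcal H[f]$ is a combination of products of $Q_{\chi\Gamma f}$ with $\Pi$ and $\Pi^*$. The operator $Z(v,\cdot)$ is also self-adjoint, hence so is $N'(v)$.

The part of $N'(v)$ that is linear in $v$ is
\[
\Pi^*Q_{(I-\chi)v}\Pi+(I-\chi)Q_{\chi\Lm v}\Pi+\Lm\chi Q_{\chi\Lm v}(I-\chi).
\]
In the first term $(I-\chi)v$ has weight $\jap x^{-1}$. In the other two we use that $I-\chi$ is of class $(\frac12,-\frac12)$. So all three are of class $(0,-1)$. The rest of $N'(v)$ is
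\[
\mB'^*L\mB'+Q_v\mB'+\mB'^*Q_v\Phi'+\Phi'^*\big(Q_{\mB(v)}+F'_{\ge3}(\Phi(v))\big)\Phi'+\mathcal H[F(\Phi(v))-Lv].
\]
The first three terms contain a factor of class $(\frac12,-\frac12)$ and one of class $(-\frac12,-\frac12)$. For the last two, $\Phi'$ is of class $(0,0)$, and both $\mB(v)$ and $F(\Phi(v))-Lv$ have weight $\jap x^{-1}$. This proves (i).

These expressions are analytic in $v$. They are built from multiplications, Fourier multipliers and $\chi$. By the Leibniz rule, a commutator with a derivative falls either on one occurrence of $v$ or on one occurrence of $\chi$. In the second case the bounds are unchanged, by Lemma \ref{lem:basic}(iii). Together with Cauchy's estimates this gives (ii) and (iii).
\end{proof}

From now on $X:=X^{n_0+2}_{1/2}$, with $n_0$ large enough for Lemma \ref{lem:cubic} to apply in $X_a^{n_0}$.

\section{Inversion of the linearized operator}\label{sec:inv}

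Let $s>n_0$ be an integer, to be chosen in Section \ref{sec:far}, and let $\Theta:=(1-\pa_t^2-\Delta)^s$. Define the Hilbert space
\[
Y:=\{v\text{ symmetric}:\ \|v\|_Y:=\|\Theta v\|_{E^{-1,-1}}<\infty\}.
\]
Its elements are very smooth but need not decay: $Y\subset X^{2s-1}_{-1}$. Note that $\Theta\bar u\in E^{0,-1}$. Fix a radial $\zeta_1\in C_c^\infty(\R^2,[0,1])$ equal to $1$ near the origin, and put $\zeta(x):=\zeta_1(x/R)$ for $R\ge1$. Constants may depend on $s$, but never on $R$.

\subsection{Paralinearization}

Let $S_j$, $j\ge0$, be the usual radial Littlewood-Paley cut-offs to $|(l,\xi)|\lesssim2^j$. Put $S_{-1}:=0$ and $\Delta_j:=S_j-S_{j-1}$. For $w$ symmetric and small in $X$ define
\[
\mM(w):=\sum_{j\ge0}M_j\Delta_j,\qquad M_j:=\int_0^1N'(S_{j-1}w+\lm\Delta_jw)\,d\lm,
\]
\[
\mL(w):=L+\zeta\big[\mM(w)+Z(w,\cdot)\big]\zeta .
\]
These operators preserve symmetric pairs. Since $M_j\Delta_jw=N(S_jw)-N(S_{j-1}w)$, we have Meyer's formula $\mM(w)w=N(w)$. Hence
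\begin{equation}\label{meyer}
\mL(\zeta v)v=Lv+\zeta\,(\mF-L)(\zeta v).
\end{equation}

\begin{lemma}\label{lem:conj}
On symmetric pairs, $\Theta\mL(w)\Theta^{-1}=L+\mE_0+\mE_1$. Here $\mE_0:=\zeta N'(w)\zeta$ is self-adjoint and of class $(0,-1)$, and $\mE_1$ has order $(-1,-1)$. Their norms are $O(\|w\|_X)$.
\end{lemma}

\begin{proof}
The Leibniz rule gives $\Theta T\Theta^{-1}=\sum_{|\alpha|\le2s}(\ad^\alpha T)\Theta_\alpha$. Here $\Theta_0=I$, and $\Theta_\alpha$ is a multiplier with a smooth symbol of order $-|\alpha|$ in $(l,\xi)$.

Let $w_j:=S_{j-1}w+\lm\Delta_jw$. Bernstein's inequalities give $|\pa^\beta w_j|\lesssim2^{j(|\beta|-2)_+}\|w\|_X$. They also show that $w_j-w$ is $O(2^{j(i-2)}\|w\|_X)$ in $X^{n_0+i}_{1/2}$, for $i=0,1$. Define
\[
R_{j,\alpha}:=\ad^\alpha(M_j-N'(w))\quad\text{if }|\alpha|\le1,\qquad R_{j,\alpha}:=\ad^\alpha M_j\quad\text{if }|\alpha|\ge2.
\]
By Lemma \ref{lem:lin}, $R_{j,\alpha}$ has order $(0,-1)$ and norm $O(2^{j(|\alpha|-2)}\|w\|_X)$. Moreover
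\[
\Theta\mM(w)\Theta^{-1}=N'(w)+\sum_{|\alpha|=1}(\ad^\alpha N'(w))\Theta_\alpha+\sum_{j,\alpha}R_{j,\alpha}\Theta_\alpha\Delta_j .
\]
The first sum has order $(-1,-1)$. As an operator of order $(-1,0)$, $\Theta_\alpha\Delta_j$ has norm $O(2^{j(1-|\alpha|)})$. So the terms of the last sum have order $(-1,-1)$ and norm $O(2^{-j}\|w\|_X)$. Finally $\Theta\zeta\Theta^{-1}-\zeta$ has order $(-1,0)$, and the contribution of $Z$ goes into $\mE_1$ by Lemma \ref{lem:Z}.
\end{proof}

\subsection{The virial estimate}

\begin{theorem}[Right inverse]\label{thm:inv}
There are $\rho_s,C_s>0$ with the following property. Let $w$ be symmetric with $\|w\|_X\le\rho_s$. For every symmetric $f$ with $\Theta f\in E_*^{0,0}$ there is $v\in Y$ such that
\[
\mL(w)v=f,\qquad\|v\|_Y\le C_s\|\Theta f\|_{E_*^{0,0}} .
\]
\end{theorem}

\begin{proof}
Let $\mathcal P:=L+\mE_0+\mE_1$. We claim that every symmetric Schwartz pair $z=(\eta,\psi)$ satisfies
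\begin{equation}\label{dual}
\|z\|:=\|z\|_{E^{0,0}}\lesssim\|\mathcal P^*z\|_{E_*^{1,1}} .
\end{equation}
Let $A:=x\cdot\nabla+1$, which is skew-adjoint, and let
\[
\mathsf Mz:=\big((A+\tfrac14)\eta,\ (A-\tfrac14)\psi\big).
\]
The operator $\mathsf M$ preserves symmetric pairs and has order $(1,1)$. In $\jap{Lz,\mathsf Mz}$ the two terms containing $\pa_t$ cancel. For a real radial multiplier $p(|D_x|)$ one has $\jap{p\eta,A\eta}=\frac12\jap{|D_x|p'(|D_x|)\eta,\eta}$. Since $\lm G_0'(\lm)\ge G_0(\lm)$, it follows that
\[
\jap{Lz,\mathsf Mz}\ge\tfrac14\jap{(1-\kappa\Delta)\eta,\eta}+\tfrac14\jap{G_0\psi,\psi}.
\]
Next, $\jap{\mE_0z,Az}=\frac12\jap{[\mE_0,A]z,z}$ and $\jap{\mE_1^*z,\mathsf Mz}=\jap{z,\mE_1\mathsf Mz}$. By Lemma \ref{lem:conj}, the operators $\mE_0$, $[\mE_0,A]$ and $\mE_1\mathsf M$ have order $(0,0)$ and norm $O(\|w\|_X)$. Therefore
\[
\|\eta\|_{H^{1,0}}^2+\jap{G_0\psi,\psi}\lesssim\|\mathcal P^*z\|_{E_*^{1,1}}\|z\|+\|w\|_X\|z\|^2 .
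\]
It remains to control the low spatial frequencies of $\psi$. Since $\psi$ has zero mean in time, the first component of $\mathcal P^*z$ gives
\[
\|\psi\|_{H^{-1,0}}\le\|\pa_t\psi\|_{H^{-1,0}}\lesssim\|\mathcal P^*z\|_{E_*^{0,0}}+\|\eta\|_{H^{1,0}}+\|w\|_X\|z\|.
\]
Also $\|\psi\|^2_{H^{1/2,0}}\lesssim\jap{G_0\psi,\psi}+\|\psi\|^2_{H^{-1,0}}$. For $\rho_s$ small these inequalities imply \eqref{dual}.

By \eqref{dual}, the functional $\mathcal P^*z\mapsto\jap{\Theta f,z}$ is well defined and bounded for the norm of $E_*^{1,1}$. By the Hahn-Banach theorem it is represented by a symmetric $\tilde v\in E^{-1,-1}$, with norm at most $C_s\|\Theta f\|_{E_*^{0,0}}$. Then $\mathcal P\tilde v=\Theta f$, and we take $v:=\Theta^{-1}\tilde v$.
\end{proof}

We apply this to $f=-\e\mL(w)\bar u$, for which $\Theta f=-\e(\mE_0+\mE_1)\Theta\bar u$.

\begin{corollary}\label{cor:inv}
There is $C_1$ such that, for $w$ as above and every $\e>0$, there exists $v\in Y$ with
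\begin{equation}\label{linsol}
\mL(w)v=0,\qquad\|v-\e\bar u\|_Y\le C_1\e\|w\|_X .
\end{equation}
\end{corollary}

\section{Far field analysis}\label{sec:far}

Corollary \ref{cor:inv} requires the decay $\jap x^{-1/2}$ of $w$, but does not return it for $v$. We now show that solutions of the nonlinear equation recover it.

In this section $j=(l,\pm)$ with $l\ne0$, and $-j:=(-l,\mp)$. We put
\[
p_j:=\pm k_l,\qquad e_j:=\Big(1,\ i\,\frac{1+\kappa k_l^2}{\om l}\Big).
\]
For a function, $f=\mO(\varpi)$ means $\|f\|_{X^n[\varpi]}\le C$. For a sequence, $b_j=\mO(\varpi)$ means $|b_j(r)|\le C|l|^{-n}\varpi(r)$ for $r\ge1$. The integer $n$ may decrease from one formula to the next, but it tends to infinity with $s$. Both $n$ and $C$ are independent of $\e$, $R$ and $r$.

\begin{lemma}\label{lem:ode}
Let $0\le\beta\le\frac14$. Suppose $\|v\|_Y\lesssim\e$ and $Lv=f=\mO(\e\jap x^{-3/2+\beta})$. Then, for $r\ge1$,
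\begin{equation}\label{expansion}
v=r^{-1/2}\sum_ja_j(r)\,e_j\,e^{il(t-m\theta)+ip_jr}+\mO(\e r^{-3/2+\beta}).
\end{equation}
The $a_j$ depend linearly on $v$ and satisfy $a_{-j}=\overline{a_j}$ and $a_j(1)=\mO(\e)$. The functions $a_j'$ and their first $n$ derivatives are $\mO(\e r^{-1+\beta})$. More precisely,
\begin{equation}\label{ode}
a_j'(r)=\frac{r^{1/2}e^{-ip_jr}}{2ip_j}\,g_l(r,0)+\mO(\e r^{-3/2}),\qquad
g_l:=-\frac{|D_x|+k_l}{d_l(|D_x|)}\big(G_0f_{1,l}-i\om lf_{2,l}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $v=(\eta,\psi)$. We have $\psi_0=0$ and $\eta_0=(1-\kappa\Delta)^{-1}f_{1,0}$, which goes into the remainder. For $l\ne0$, eliminating $\psi_l$ and using \eqref{dl} gives
\[
(\Delta+k_l^2)\eta_l=g_l,\qquad\psi_l=\frac i{\om l}\big[(1+\kappa k_l^2)\eta_l-\kappa g_l-f_{1,l}\big].
\]
The multiplier $(|\xi|+k_l)/d_l$ is rough of order $0$. So the function with Fourier coefficients $g_l$ satisfies the same bound as $f$.

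By symmetry $\eta_l=r^{-1/2}y_l(r)e^{-iml\theta}$, where $y_l=y_{-l}$ is real, and
\[
y_l''+k_l^2y_l=r^{1/2}g_l(r,0)+(m^2l^2-\tfrac14)r^{-2}y_l .
\]
Define $a_j:=\frac12e^{-ip_jr}\big(y_l+y_l'/(ip_j)\big)$. Then
\[
y_l=\sum_\pm a_{(l,\pm)}e^{\pm ik_lr},\qquad a_j'=\frac{e^{-ip_jr}}{2ip_j}(y_l''+k_l^2y_l).
\]
Since $v=\mO(\e\jap x)$, we have $y_l=\mO(\e r^{3/2})$. Hence $a_j'=\mO(\e r^{-1/2})$, and so $y_l=\mO(\e r^{1/2})$. Inserting this bound in the equation again gives \eqref{ode}. The remaining statements follow from these formulas and their derivatives.
\end{proof}

\begin{theorem}[Sharp decay]\label{thm:decay}
Let $s$ be large and $\e$ small, and let $1\le R\le\infty$, with $\zeta=1$ if $R=\infty$. Suppose that $v\in Y$ satisfies
\begin{equation}\label{trunc}
Lv+\zeta\,(\mF-L)(\zeta v)=0,\qquad\|v\|_Y\le(1+\|\bar u\|_Y)\,\e,\qquad\|\zeta v\|_X\le\e^{1/2}.
\end{equation}
Then $v=\mO(\e\jap x^{-1/2})$. In particular $\|v\|_X+\|\zeta v\|_X\le C_2\e$, with $C_2$ independent of $\e$ and $R$. If $R=\infty$, there are constants $a_j^\infty=\mO(\e)$ such that
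\begin{equation}\label{limit}
a_j(r)=a_j^\infty e^{i\nu_j\log r}+\mO(\e r^{-1/5}),\qquad\nu_j=\sum_{j'}\beta_{jj'}|a_{j'}^\infty|^2,
\end{equation}
with real coefficients $\beta_{jj'}$ depending only on $\kappa,h,\om$.
\end{theorem}

\begin{proof}
Let $w:=\zeta v$, $f:=Lv$, $\delta:=1/200$ and $a:=\frac12-3\delta$.

\textsc{Step 1: almost sharp decay.}
On each set $\T\times B(x,1)$ we interpolate between the bounds for $w$ in $X$ and in $X^{2s-1}_{-1}$. This gives $w=\mO(\e^{1/2}\jap x^{-1/2+\delta})$, with $n=\lfloor\frac23\delta(2s-1)\rfloor$. By Lemma \ref{lem:cubic}, $f=\mO(\e\jap x^{-3/2+3\delta})$. Then Lemma \ref{lem:ode} yields
\begin{equation}\label{almost}
a_j=\mO(\e r^{3\delta}),\qquad a_j'=\mO(\e r^{-1+3\delta}),\qquad v,w=\mO(\e\jap x^{-a}).
\end{equation}

\textsc{Step 2: the equation for the amplitudes.}
Fix $r\ge4$ and $x_*:=(r,0)$. We compare $w$ with the sum of plane waves
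\[
W(t,x):=\zeta(x_*)\,r^{-1/2}\sum_ja_j(r)\,e_j\,e^{ilt+ip_jx_1}=\mO(\e r^{-a}).
\]
In the disc $|x-x_*|\le r^{1/2}$, the functions $|x|-x_1$, $\theta$, $(|x|/r)^{-1/2}-1$ and $\zeta(x)-\zeta(x_*)$ are $O(\jap{x-x_*}^2/r)$, together with their derivatives. By Lemma \ref{lem:ode}, in this disc
\[
w-W=\mO\big(\e r^{-a}\jap{x-x_*}^2/r\big).
\]
Outside the disc $\jap{x-x_*}^2/r\ge1$, and we bound $w$ and $W$ separately. With $\varpi:=\jap x^{-1}+r^{-1}$, we obtain on the whole plane
\[
w,W=\mO(\e\varpi^a),\qquad w-W=\mO\big(\e\varpi^ar^{-1/4}\jap{x-x_*}^{1/2}\big).
\]
Similarly $\zeta-\zeta(x_*)=\mO(r^{-1/4}\jap{x-x_*}^{1/2})$. Lemma \ref{lem:cubic} now gives
\[
f=-\zeta(x_*)\,\mC(W,W,W)+\mO\big(\e^3\varpi^{3a}r^{-1/4}\jap{x-x_*}^{1/2}\big)+\mO(\e^2\jap x^{-4a}).
\]
These weights are admissible, so they are preserved by the multipliers in \eqref{ode}. At the point $x_*$, the two remainders contribute $\mO(\e^3r^{-5/4+9\delta})$ and $\mO(\e^2r^{-3/2+12\delta})$ to $a_j'$.

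Each wave $e_je^{ilt+ip_jx_1}$ is fixed by $\mathcal J$. Since $\mC$ commutes with translations and with $\mathcal J$, it maps three such waves to $(b_1,ib_2)$ times the product of the exponentials, with $b_1,b_2$ \emph{real}. These numbers grow at most polynomially in the frequencies, because $\mC$ is bounded for the weight $1$. The corresponding coefficient of $g_l$ is then real. We conclude that
\begin{equation}\label{ampleq}
a_j'=\frac{i\zeta^4}r\sum_{l_1+l_2+l_3=l}\gamma_{jj_1j_2j_3}\,a_{j_1}a_{j_2}a_{j_3}\,e^{i\phi r}+\mO(\e r^{-6/5}),
\qquad\phi:=p_{j_1}+p_{j_2}+p_{j_3}-p_j .
\end{equation}
Here $\zeta=\zeta(r,0)$, and the coefficients $\gamma_{jj_1j_2j_3}$ are real and polynomially bounded. For $1\le r\le4$ this follows directly from \eqref{almost}.

\textsc{Step 3: resonances.}
Put $j_4:=-j$, so that $\sum_{i=1}^4l_i=0$ and $\phi=\sum_{i=1}^4p_{j_i}$. By \eqref{NR}, either $|\phi|\ge\gamma(\max|l_i|)^{-\tau}$, or the four numbers $p_{j_i}$ cancel in pairs.

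In the second case, after renumbering, $p_{j_1}=-p_{j_2}$ and $p_{j_3}=-p_{j_4}$. So $l_2=\pm l_1$ and $l_4=\pm l_3$, and the two signs agree because the $l_i$ are nonzero with sum zero. With the minus sign, $j_2=-j_1$ and $j_4=-j_3$. With the plus sign, $l_3=-l_1$, so $\{j_3,j_4\}=\{-j_1,-j_2\}$. In both cases the indices form two opposite pairs, and the monomial in \eqref{ampleq} is $|a_{j'}|^2a_j$ for some $j'$. The resonant terms therefore add up to
\[
\frac{i\zeta^4}r\mu_ja_j,\qquad\mu_j(r):=\sum_{j'}\beta_{jj'}|a_{j'}(r)|^2\in\R,
\]
where the $\beta_{jj'}$ are real and polynomially bounded.

\textsc{Step 4: integration.}
Define
\[
\tilde a_j:=a_j-\frac{\zeta^4}r\sum_{\substack{l_1+l_2+l_3=l\\ \phi\ne0}}\frac{\gamma_{jj_1j_2j_3}}\phi\,a_{j_1}a_{j_2}a_{j_3}\,e^{i\phi r}.
\]
The coefficients and the divisors cost a fixed power of $\max|l_i|$, which is absorbed when $s$ is large. By \eqref{almost}, $\tilde a_j-a_j=\mO(\e^3r^{-1+9\delta})$. Using also \eqref{ampleq} and $|\pa_r\zeta|\lesssim1/r$, we get
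\[
\tilde a_j'=\frac{i\zeta^4}r\mu_j\tilde a_j+\mO(\e r^{-6/5}).
\]
Since $\mu_j$ is real, $|\tilde a_j|'=\mO(\e r^{-6/5})$. Hence $a_j=\mO(\e)$, and \eqref{expansion} gives $v=\mO(\e\jap x^{-1/2})$.

Moreover $|a_j(r)|$ converges as $r\to\infty$, with error $\mO(\e r^{-1/5})$. So $\mu_j$ converges to a limit $\nu_j$, with error $O(\e^2|l|^Cr^{-1/5})$. If $\zeta=1$, the derivative of $e^{-i\nu_j\log r}\tilde a_j$ is therefore $\mO(\e r^{-6/5})$, which gives \eqref{limit}.
\end{proof}

\section{Fixed point argument and measure of the frequency set}\label{sec:fix}

\subsection{Construction of the solution}

We use the Kakutani-Fan theorem \cite{Fan}. Let $\mathcal K$ be a nonempty compact convex subset of a Hausdorff locally convex space. If a set-valued map $\mathcal S$ from $\mathcal K$ to itself has closed graph and nonempty convex values, then $v\in\mathcal S(v)$ for some $v$.

Fix $s$ so large that all the estimates of Section \ref{sec:far}, and those below, hold with $n\ge n_*+n_0+2$. Then let $\e$ be small.

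\begin{lemma}\label{lem:fix}
For every $1\le R<\infty$ there is $v_R\in Y$ satisfying \eqref{trunc}, with
\[
\|v_R\|_X\le C_2\e,\qquad\|v_R-\e\bar u\|_Y\le C_1C_2\e^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K:=\{v\in Y:\|v-\e\bar u\|_Y\le\e\}$. With the weak topology it is convex, compact and metrizable. For $v\in\mathcal K$ put
\[
\lm(v):=\frac{\e^{1/2}}{\max\{\e^{1/2},\|\zeta v\|_X\}},\qquad w(v):=\lm(v)\,\zeta v .
\]
Thus $\|w(v)\|_X\le\e^{1/2}$, with equality if $\lm(v)<1$. Since $\zeta$ has compact support, Rellich's theorem shows that $w:\mathcal K\to X$ is continuous.

Let $\mathcal S(v)$ be the set of all solutions of \eqref{linsol} with $w=w(v)$. It is convex, it is nonempty by Corollary \ref{cor:inv}, and it lies in $\mathcal K$ if $C_1\e^{1/2}\le1$. By Lemma \ref{lem:lin}(iii) the $M_j$ are Lipschitz in $w$, uniformly in $j$. Also $\sum_j\|\Delta_j\zeta v'\|_{E^{0,-1}}\lesssim\|v'\|_Y$. Hence $\mL(w)-L:Y\to E_*^{0,0}$ depends continuously on $w\in X$ in operator norm. It follows that $\mathcal S$ has closed graph.

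Let $v$ be a fixed point and $v_R:=\lm(v)v$. Then $w(v)=\zeta v_R$, and $\mL(\zeta v_R)v_R=0$ by linearity. By \eqref{meyer}, $v_R$ satisfies \eqref{trunc}. Theorem \ref{thm:decay} gives $\|w(v)\|_X\le C_2\e<\e^{1/2}$. So $\lm(v)=1$ and $v_R=v$. The last bound follows from \eqref{linsol}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Along a sequence $R\to\infty$, the functions $v_R$ converge weakly in $Y$ to some $v$, which satisfies the two bounds of Lemma \ref{lem:fix}. They converge locally with $n_0+2$ derivatives and are bounded in $X$. Hence $\zeta v_R\to v$ in $X^{n_0}_{1/3}$. By the continuity statement in Lemma \ref{lem:cubic},
\[
0=\mF(v)=(I+\mB'(v)^*)\,F(\Phi(v)).
\]
The function $F(\Phi(v))$ belongs to $E_*^{0,-1}$. On this space $\mB'(v)^*$ has norm $O(\e)$, by Lemma \ref{lem:lin}. Therefore $u:=\Phi(v)$ is a symmetric solution of $F(u)=0$.

Apply Theorem \ref{thm:decay} with $R=\infty$. It gives $v=\mO(\e\jap x^{-1/2})$. By Lemma \ref{lem:cubic},
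\[
u-v=\mO(\e^2\jap x^{-1}),\qquad L(v-\e\bar u)=\mO(\e^2\jap x^{-3/2}).
\]
Since $\|v-\e\bar u\|_Y\lesssim\e^2$, Lemma \ref{lem:ode} applies to $v-\e\bar u$, with $\beta=0$ and $\e^2$ in place of $\e$. The amplitudes of this difference are $\mO(\e^2\log(2+r))$. This proves \eqref{bounds}.

The first component of the sum in \eqref{expansion} equals
\[
4\sum_{l\ge1}\operatorname{Re}\big(a_{(l,+)}e^{ik_lr}\big)\cos l(t-m\theta).
\]
So \eqref{limit} gives \eqref{asymp}, with $A_le^{i\vartheta_l}:=4a^\infty_{(l,+)}$ and $\nu_l:=\nu_{(l,+)}$. It also gives the formula for $\nu_l$, because $|a_j|$ depends only on $|l|$.

Finally, by the asymptotics of Bessel functions and \eqref{ode}, the amplitudes of $\bar u$ have modulus $\frac14|c_l|\sqrt{2/(\pi k_l)}+\mO(r^{-1/2})$. Comparing the amplitudes of $v$ and $\e\bar u$ at $r=\e^{-5}$ gives the first estimate in \eqref{ampl}.
\qed

\subsection{Measure estimates}\label{sec:measure}

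\noindent\textbf{Proof of Lemma \ref{lem:NR}.}
Write $\om=e^\lm$, with $\lm$ in a compact interval $I$. We study the analytic functions
\[
f(\lm):=\sum_{i=1}^pn_iK(l_ie^\lm),
\]
with $l_i,n_i$ as in \eqref{NR}.

\textsc{Step 1: asymptotics.}
As $y\to\infty$, $K(y)=y^{2/3}\mathsf f(y^{-4/3})$ up to a term that decreases rapidly with all its derivatives. Here $\mathsf f$ is the positive analytic solution of $\kappa\mathsf f(z)^3+z\mathsf f(z)=1$ near $z=0$. It is not a polynomial, since it would divide $1$ and it is not constant. Hence, as $\lm\to+\infty$,
\begin{equation}\label{Kexp}
\mathsf k(\lm):=(\pa_\lm-\tfrac23)K(e^\lm)\sim\sum_{q\in\mathcal Q}b_q\,e^{\sigma_q\lm},\qquad\sigma_q:=\tfrac23-\tfrac43q,
\end{equation}
where $\mathcal Q$ is an infinite set of positive integers and $b_q\ne0$. The expansion can be differentiated. For $p'\le p$ put $g_{p'}(\lm):=\sum_{i\le p'}n_i\mathsf k(\lm+\log l_i)$, so that $g_p=f'-\frac23f$.

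Let $q_1<\dots<q_4$ be the first elements of $\mathcal Q$, and $z_i:=l_i^{-4/3}$. The determinant of $(z_i^{q_\nu})_{i,\nu\le p'}$ is a Vandermonde determinant times a Schur polynomial, which is nonzero and has nonnegative integer coefficients. Its modulus is therefore bounded below by a negative power of $l_{p'}$. By Cramer's rule there are $c_1>0$ and $\tau_1\ge1$ such that
\begin{equation}\label{vdm}
\max_{\nu\le4}\Big|\sum_{i\le p'}n_i\,l_i^{\sigma_{q_\nu}}\Big|\ge c_1\,l_{p'}^{-\tau_1}.
\end{equation}

\textsc{Step 2: non-degeneracy.}
We claim that there is an integer $J$ such that
\begin{equation}\label{nondeg}
\max_{0\le j\le J}|f^{(j)}(\lm)|\ge J^{-1}l_p^{-J}\qquad\text{for all }f\text{ and all }\lm\in I .
\end{equation}
If not, choose a counterexample for each $J$. Along a subsequence, $p$ and the $n_i$ are constant, the points converge to some $\lm_*$, and each $l_i$ is either constant or tends to infinity.

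Suppose that $l_1,\dots,l_{p'}$ are constant, with $p'\ge1$, and the others tend to infinity. Then $g_p\to g_{p'}$ in $C^\infty(I)$. So the analytic function $g_{p'}$ vanishes to infinite order at $\lm_*$, hence on all of $\R$. This contradicts \eqref{Kexp} and \eqref{vdm}.

Suppose now that $l_1\to\infty$. Let $p'$ be the first index with $l_{p'+1}>l_{p'}^{2\tau_1}$, or $p'=p$ if there is none. Then $g_p-g_{p'}=O(l_{p'}^{-4\tau_1/3})$ with all derivatives, and $l_{p'}\le l_1^{(2\tau_1)^3}$. So there is a fixed $\bar q\ge q_4$ such that
\[
g_p(\lm)=\sum_{q\in\mathcal Q,\ q\le\bar q}b_q\Big(\sum_{i\le p'}n_il_i^{\sigma_q}\Big)e^{\sigma_q\lm}+o(l_{p'}^{-\tau_1})\qquad\text{in }C^{\bar q}(I).
\]
The coefficients of this exponential sum are controlled by its derivatives of order at most $\bar q$ at any point of $I$. By \eqref{vdm}, $\max_{j\le\bar q+1}|f^{(j)}|\gtrsim l_p^{-\tau_1}$ on $I$. This is again a contradiction for large $J$, and \eqref{nondeg} is proved.

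\textsc{Step 3: covering.}
The derivatives of $f$ are $O(l_p)$. By \eqref{nondeg}, we can split $I$ into $O(l_p^{J+1})$ intervals, on each of which some $|f^{(j)}|$ with $j\le J$ stays above $(2J)^{-1}l_p^{-J}$. Recall that, if $|f^{(j)}|\ge\mu$ on an interval and $j\ge1$, then the set where $|f|<\rho$ has at most $j+1$ components there, of total length $O((\rho/\mu)^{1/j})$. So for $\tau>J$ and $l_p$ large, the set $\{\lm\in I:|f(\lm)|<l_p^{-\tau}\}$ is covered by $O(l_p^{J+1})$ intervals of length $O(l_p^{-(\tau-J)/J})$.

There are $O(l^3)$ functions $f$ with $l_p=l$. Hence the points that belong to infinitely many of these sets form a set $\mathcal N_\tau$ of Hausdorff dimension at most $J(J+5)/(\tau-J)$. If $e^\lm$ does not satisfy \eqref{NR}, then either $\lm\in\mathcal N_\tau$ for every $\tau$, or $\lm$ is one of the countably many zeros of the functions $f$. Letting $\tau\to\infty$ proves the lemma.
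\qed

\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{lem:basic}.}
If $f\in X^n_a$, then $|\pa^\alpha f|\lesssim\jap x^{-a}$ for $|\alpha|\le n-2$. Moreover $[x\cdot\nabla,f]$ is the multiplication by $x\cdot\nabla f$. This gives (i).

Split a symbol as $p=p^\sharp+p^\flat$, where $p^\flat$ is $p-p(0)$ times a cut-off to $|\xi|\le1$. The symbol $p^\sharp$ is smooth, and its iterated commutators with $x$ are multipliers bounded by $C\jap\xi^\mu$. So it acts on Sobolev spaces with any weight $\jap{x-x_*}^a$, uniformly in $x_*$, with a loss of $\mu$ derivatives.

A dyadic decomposition near $\xi=0$ shows that the kernel of $p^\flat$ and all its derivatives are $O(\jap x^{-3})$. Convolution with $\jap x^{-3}$ is bounded on $\jap x^{-a}L^2(\R^2)$ for $|a|<2$. Indeed, let $a\ge0$ and consider the kernel $\jap x^a\jap{x-y}^{-3}\jap y^{-a}$. For $|x|\le2|y|$ it is dominated by an integrable convolution kernel, and for $|x|\ge2|y|$ it is square integrable. The case $a<0$ follows by duality.

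Admissible weights satisfy $\jap\cdot^{-3}*\varpi\lesssim\varpi$. This follows from $\jap{y-x_*}^b\lesssim\jap{x-y}^{1/2}\jap{x-x_*}^b$ and from $\jap\cdot^{-5/2}*\jap\cdot^{-a}\lesssim\jap\cdot^{-a}$ for $0\le a\le2$. Dependence on $l$ is handled by Parseval's identity in time. We have proved the bounds for multipliers in (ii) and (iv). The commutator $[x\cdot\nabla,p]$ has symbol $-\xi\cdot\nabla_\xi p$. It is regular of order $\mu$ if $p$ is regular, and rough of order $\mu+1$ if $p$ is rough. This completes (ii).

For (iii) we use a standard fact \cite[Chapter 18]{Ho3}. A symbol with
\[
|\pa_x^\alpha\pa_\xi^\beta p|\lesssim\jap x^{\nu-|\alpha|}\jap\xi^{\mu-|\beta|}\qquad\text{for all }\alpha,\beta
\]
defines an operator of order $(\mu,\nu)$, for all $\sigma$ and $a$. Its commutators with $x\cdot\nabla$ and with $\nabla$ have symbols of the same kind.

The symbol $\chi_1:=\chi_0(\jap\xi/\jap x)$ satisfies these bounds with $(\mu,\nu)=(-b,b)$, and $1-\chi_1$ satisfies them with $(b,-b)$. The derivatives of $\chi_1$ of order $j\ge1$ are $O((\jap x+\jap\xi)^{-j})$. All moments of $\varphi$ of positive order vanish, so Taylor's formula shows that $\varphi*_x\chi_1-\chi_1$ is a Schwartz function. This proves the statements on $\chi$ and $I-\chi$ in (iii). Those in (iv) follow, because $\chi$ and $\jap x^2(I-\chi)$ have symbols in $S^0_{1,0}$ and $S^2_{1,0}$.

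Finally, let $p$ be rough, and write
\[
[x\cdot\nabla,p\chi]=[x\cdot\nabla,p]\,\chi+p\,[x\cdot\nabla,\chi].
\]
In the first term we use that $\chi$ has order $(-b-1,b+1)$. Both terms then have order $(\mu-b,b+1)$, as required. The operator $\chi p$ is treated by taking adjoints.
\qed

\end{document}
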